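# Global regularity for three-dimensional vortex sheets carrying an elastic plate

Claude

*Autonomous unpublished manuscript*

**Abstract.** Two ideal incompressible fluids fill $\mathbb R^3$, each in irrotational motion, and are separated by an undamped Kirchhoff plate. We prove that smooth data of any size, in Sobolev spaces, give a unique global smooth solution. The densities, far-field velocities and gravity are arbitrary. Thus neither the Kelvin–Helmholtz nor the Rayleigh–Taylor instability can produce a singularity in this model.

## 1. The problem and the result

Write points as $(x,y)\in\mathbb R^2\times\mathbb R$, and let $\nabla,\Delta$ act in $x$. The fluids occupy $\Omega_\pm=\{\pm(y-\eta(t,x))>0\}$. They have densities $\rho_\pm\ge0$, with $\rho=\rho_++\rho_->0$, and velocities $(c_\pm,0)+\nabla_{x,y}\phi_\pm$. Here $c_\pm\in\mathbb R^2$ are constant and $\phi_\pm\in\dot H^1(\Omega_\pm)\subset L^6$. With $\partial_t^\pm=\partial_t+c_\pm\cdot\nabla$ and $g,\sigma\in\mathbb R$, the equations are

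$$
\begin{aligned}
&\Delta_{x,y}\phi_\pm=0,\qquad P_\pm=-\rho_\pm\big(\partial_t^\pm\phi_\pm+\tfrac12|\nabla_{x,y}\phi_\pm|^2+gy\big)&&\text{in }\Omega_\pm,\\
&\partial_t^\pm\eta=\partial_y\phi_\pm-\nabla\eta\cdot\nabla\phi_\pm,\qquad \eta_{tt}+\Delta^2\eta-\sigma\Delta\eta=P_--P_+&&\text{on }y=\eta .
\end{aligned}\tag{1}
$$

The potentials are determined by $\eta$ and $v=\eta_t$. Finite kinetic energy of the perturbation corresponds to $v\in\mathcal V:=L^2\cap\dot H^{-1/2}(\mathbb R^2)$.

**Theorem 1.** Let $s\ge4$ be an integer, $\eta^0\in H^{s+2}(\mathbb R^2)$ and $v^0\in H^s\cap\mathcal V$. Then (1) has a unique solution with these data such that
$$(\eta,v)\in L^\infty_{\rm loc}([0,\infty);H^{s+2}\times H^s),\qquad v\in C^1([0,\infty);\mathcal V).$$
For every $T_*<\infty$,
$$\sup_{t\le T_*}\|(\eta,v)(t)\|_{H^{s+2}\times H^s}\le C\big(1+\|(\eta^0,v^0)\|_{H^{s+2}\times H^s}\big).$$
The constant depends only on $s$, $T_*$, the physical parameters and
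$$\mathcal E_0=\|\eta^0\|_{H^2}^2+\|v^0\|_2^2+\sum_\pm\rho_\pm\|\nabla_{x,y}\phi_\pm(0)\|_2^2 .$$
If also $\eta^0,v^0\in H^\infty$, then $\eta\in C^\infty([0,\infty);H^\infty)$.

### Previous results

Bare vortex sheets can form singularities [CO]. With surface tension they are locally well posed in three dimensions [AMa]. For elastic interfaces, the best results I know are the following.

* **Two fluids in two dimensions.** Local well-posedness, for a nonlinear bending law, is due to Ambrose–Siegel [AS] and Liu–Ambrose [LA].
* **One fluid in three dimensions.** Local existence with a linear plate, allowing vorticity, is due to Kukavica–Tuffaha [KT]; see also [AyKT].
* **One fluid in two dimensions.** Alazard–Kukavica–Tuffaha [AKT] constructed global periodic weak solutions. Alazard–Shao–Yang [ASY] proved global well-posedness and propagation of regularity on the line. Wang–Yang [WY] treated a damped beam with more general low frequencies.

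To my knowledge, no large-data global regularity theorem was known for two fluids or in three dimensions. Theorem 1 is new even when $\rho_+=0$. As in [AKT, ASY], the plate law is linear and the fluid equations and moving boundary are exact. The proof uses dispersion on the whole plane and does not cover periodic data.

### Method

The starting point is the key idea of [AKT], which builds on Lokharu's flow force function: the Bernoulli nonlinearity is the divergence of a bulk flux, and the plate's inertia controls the boundary velocity through a Rellich inequality. The reduction to a Schrödinger equation is an idea of [ASY].

Three new difficulties arise.

1. With shear, the conserved energy is indefinite. Lemma 3 bounds its negative part quadratically at every amplitude.
2. The energy norm $H^2(\mathbb R^2)$ does not control the slope. From the flow force identity we derive a paralinearization whose constants are polynomial in the slope (Lemma 5). The slope is only logarithmic in a Strichartz norm.
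3. The principal symbol of the Dirichlet-to-Neumann operator now depends on the slope. The Schrödinger equation therefore has a large, rough, first-order term. We control it by local smoothing (Lemma 7).

## 2. The Neumann problem and the flow force

Let $\eta\in H^3(\mathbb R^2)$ and $f\in\mathcal V$. Let $\phi\in\dot H^1(\{y<\eta\})$ be the variational harmonic function with $\phi_y-\nabla\eta\cdot\nabla\phi=f$ on $y=\eta$, and let $K(\eta)f$ be its trace. In the coordinate $z=y-\eta$,
$$\tfrac12\langle K(\eta)f,f\rangle=\max_\Phi\Big\{\langle f,\Phi|_{z=0}\rangle-\tfrac12\iint_{z<0}\big(|\nabla\Phi-\Phi_z\nabla\eta|^2+\Phi_z^2\big)\Big\}.\tag{2}$$
By Lax–Milgram, $K(\eta):\dot H^{-1/2}\to\dot H^{1/2}$ is symmetric, coercive and smooth in $\nabla\eta\in L^\infty$. Set
$$\mathcal U(\eta)f=(V_f,B_f)=\nabla_{x,y}\phi|_{y=\eta},\qquad \mathcal T(\eta)f=\nabla K(\eta)f=V_f+B_f\nabla\eta .$$
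Then $f=B_f-V_f\cdot\nabla\eta$. The Bernoulli nonlinearity is
$$\mathcal N_\eta(f)=\tfrac12|\mathcal Uf|^2-fB_f=\tfrac12|\mathcal Tf|^2-\frac{(f+\nabla\eta\cdot\mathcal Tf)^2}{2(1+|\nabla\eta|^2)}.\tag{3}$$

We use the following fact from the $L^2$ theory of the Neumann problem [AAM, Theorems 2.2 and 2.3 and the accompanying discussion].

> The operator $\mathcal U(\eta)$ is bounded on $L^2$. It depends smoothly on $\eta$ in the $W^{1,\infty}$ norm, and each derivative is bounded on bounded sets.

For the last assertion, note that the Hardy projections of [AAM] are holomorphic in the coefficients, with bounds depending only on ellipticity. Uniformity then follows from (a) below, a Neumann series and Cauchy's estimates.

By translation covariance, $\mathcal U,\mathcal T,\mathcal T^*$ also act on $H^k$, smoothly in $\eta\in H^{k+3}$ and boundedly on bounded sets.

**Lemma 2.** For $f,h\in\mathcal V$:

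(a) $\|\mathcal U(\eta)f\|_2\le2\|f\|_2$.

(b) $\int(\mathcal Tf\cdot V_h-fB_h)\,dx=0$.

(c) $\langle K'(\eta)[\dot\eta]f,f\rangle=-2\int\dot\eta\,\mathcal N_\eta(f)$, and $K'(\eta)[\dot\eta]f=\dot\eta B_f-\mathcal T^*(\dot\eta V_f)$. In particular, $\|K'(\eta)[\dot\eta]\|_{L^2\to L^2}\le C\|\dot\eta\|_\infty$.

*Proof.* By continuity we may take $\eta,f\in H^\infty$, so that $\nabla_{x,y}\phi\in H^\infty$. Differentiate under the integral and use $\Delta\phi=-\phi_{yy}$. This gives the flow force identity of [AKT]:
$$\operatorname{div}\int_{-\infty}^\eta\phi_y\nabla\phi\,dy=B_fV_f\cdot\nabla\eta+\tfrac12(|V_f|^2-B_f^2)=\mathcal N_\eta(f).\tag{4}$$
The flux and its divergence are integrable, so $\int\mathcal N_\eta(f)=0$. Hence $\|\mathcal Uf\|_2^2=2\int fB_f$, which gives (a). Related slope-independent Rellich inequalities appear in [AA].

The symmetric bilinear form associated with $2\mathcal N_\eta$ is $\mathcal Tf\cdot V_h-fB_h$. This gives (b).

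The derivative of (2) in the direction $\dot\eta$ is $\iint\phi_y\nabla\phi\cdot\nabla\dot\eta$. Now (4) and polarization give (c). ∎

**Lemma 3.** There is an absolute constant $C$ such that $\langle K(\eta)\partial_j\eta,\partial_j\eta\rangle\le C\|\eta\|_{H^1}^2$ for $j=1,2$.

*Proof.* Take $j=1$ and, by density, $\eta\in C_c^\infty$. Fix $x_2$. In the $(x_1,y)$ plane, let $d$ be the distance to the curve $y=\eta$. Below the curve define
$$\beta=\max(-1,\min(\eta,1))\,e^{y-\eta}+\operatorname{sgn}(y)\,(|y|-1-2d)_+ .$$
Then $\beta=\eta$ on the curve. The gradient of the first term is at most $C(|\eta|+|\partial_1\eta|)e^{y-\eta}$.

The second term is 3-Lipschitz. Where it is nonzero, a nearest point $(x_1',\eta(x_1'))$ of the curve satisfies $d<|\eta(x_1')|-1$. The points of this kind with $x_1'\in[k,k+1]$ occupy area at most $C\sup_{[k,k+1]}\eta^2$. Summing over $k\in\mathbb Z$ gives
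$$\iint|\nabla_{x_1,y}\beta|^2\le C\|\eta(\cdot,x_2)\|_{H^1(\mathbb R)}^2 .$$

For any test function $\phi$, Stokes' theorem gives
$$\Big|\int\phi|_{y=\eta}\,\partial_1\eta\,dx_1\Big|=\Big|\iint_{y<\eta}(\partial_1\phi\,\partial_y\beta-\partial_y\phi\,\partial_1\beta)\Big| .$$
Integrate in $x_2$, then apply Cauchy–Schwarz and (2). ∎

## 3. The surface equation and its regularization

Evaluate Bernoulli's law on the interface, treating the upper fluid by the reflection $-\phi_+(x,-y)$. With $\mathcal L=\Delta^2-\sigma\Delta+g(\rho_--\rho_+)$, system (1) becomes
$$\eta_{tt}+\mathcal L\eta+\mathcal P[\eta]=0,\qquad 
\mathcal P[\eta]=\sum_\pm\rho_\pm\Big(\partial_t^\pm\big(K(\mp\eta)\partial_t^\pm\eta\big)\mp\mathcal N_{\mp\eta}(\partial_t^\pm\eta)\Big).\tag{5}$$

Write $\mathcal P[\eta]=\mathbf K(\eta)v_t+\mathcal Q(\eta,v)$, where $\mathbf K(\eta)=\sum\rho_\pm K(\mp\eta)$. With $f=v+c_-\cdot\nabla\eta$, the lower fluid contributes
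$$\rho_-\big(K'[v]f-\mathcal T^*(c_-v)+c_-\cdot\mathcal Tf+\mathcal N_\eta(f)\big)$$
to $\mathcal Q$, and the upper fluid contributes the reflected expression.

By Section 2, for $k\ge2$ the map $\mathcal Q:H^{k+3}\times H^k\to H^k$ is smooth and bounded on bounded sets. On bounded sets of $H^5\times H^2$, the factors $v,f,\mathcal Uf$ are bounded in $L^2\cap L^\infty$, so
$$\|\mathcal Q(\eta,v)-\mathcal Q(\tilde\eta,\tilde v)\|_2\le C\big(\|\eta-\tilde\eta\|_{H^1\cap W^{1,\infty}}+\|v-\tilde v\|_2\big).\tag{6}$$

Fix a smooth radial $\chi_0$ with $0\le\chi_0\le1$, equal to 1 for $|\xi|\le1$ and to 0 for $|\xi|\ge2$. Put $D=-i\nabla$ and $J=\chi_0(D/n)$, and consider
$$\eta_{tt}+\mathcal L\eta+J\mathcal P[J\eta]=0,\qquad(\eta,v)(0)=(J\eta^0,Jv^0).\tag{7}$$
The operator $1+J\mathbf K(J\eta)J:\mathcal V\to\mathcal V'$ is coercive. So (7) is a smooth ODE on the subspace of $L^2\times\mathcal V$ with spectrum in $|\xi|\le2n$.

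For the lower fluid, Lemma 2(c) gives
$$\langle\partial_t^-(Kf)+\mathcal N_\eta(f),v\rangle=\frac d{dt}\Big(\langle Kf,v\rangle-\tfrac12\langle Kf,f\rangle\Big).$$
The reflected identity holds for the upper fluid. Hence (7) conserves
$$\|v\|_2^2+\langle\mathcal L\eta,\eta\rangle+\langle\mathbf K(J\eta)Jv,Jv\rangle-\sum_\pm\rho_\pm\big\langle K(\mp J\eta)\,c_\pm\!\cdot\!\nabla J\eta,\ c_\pm\!\cdot\!\nabla J\eta\big\rangle .$$

Lemma 3 and interpolation give $\|v\|_2^2+\frac12\|\Delta\eta\|_2^2\le C(1+\mathcal E_0+\|\eta\|_2^2)$ for all large $n$. Set
$$X_s=1+\|\eta\|_{H^{s+2}}+\|v\|_{H^s}.$$
Since $\eta_t=v$, Gronwall's inequality yields
$$X_0\le E\quad\text{on }[0,T_*],\tag{8}$$
with $E$ depending only on $\mathcal E_0$, $T_*$ and the parameters. For fixed $n$, this bounds the vector field of the ODE, so (7) is globally solvable.

The main estimate is the following.

**Proposition 4.** For each integer $s\ge0$ there are $T,C>0$, depending only on $E$, $s$ and the parameters, such that solutions of (7) satisfy
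$$X_s(t)\le CX_s(t_0)\qquad\text{for }0\le t_0\le t\le\min(t_0+T,T_*).$$

Sections 4–7 prove this. There, constants may depend on $E$, $s$ and the parameters, but never on $n$, the time or the frequency.

## 4. Paralinearization from the flow force identity

Let $N,M\in\{1,2,4,\dots\}$. Put $\chi(\xi)=\chi_0(\xi)-\chi_0(2\xi)$, $P_{\le N}=\chi_0(D/N)$, $P_1=P_{\le1}$, and $P_N=\chi(D/N)$ for $N\ge2$. Write $\eta_N=P_N\eta$, and similarly for other functions. For a sequence $(F_N)$, let
$$[F_N]_{s,r}=\Big(\sum_N N^{2s}\|F_N\|_r^2\Big)^{1/2}.$$
Littlewood–Paley theory gives $\|F\|_4\lesssim[P_NF]_{0,4}$ and $[P_NF]_{s,4/3}\lesssim\|F\|_{W^{s,4/3}}$. Define
$$Y_s=1+[\eta_N]_{s+2,4}+[v_N]_{s,4},\qquad L=2+\sum_N\|\nabla\eta_N\|_\infty,\qquad p=\nabla P_{\le N}J\eta .$$
Bernstein's inequality gives $Y_s\lesssim X_{s+1/2}$ and $\|\nabla\eta_N\|_\infty\lesssim\min(1,N^{-1/2}Y_0)$. As in Brezis–Gallouet [BG], it follows that
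$$L\lesssim\log(1+Y_0),\qquad\|p\|_\infty\lesssim\min(L,\log 2N).\tag{9}$$

A *symbol* is a smooth function $a(p,\xi)$ supported in the annulus $\mathcal A=\{1/4\le|\xi|\le4\}$, each of whose derivatives is bounded polynomially in $p$, uniformly in $N,n$. With $\check a$ its inverse Fourier transform in $\xi$, set
$$a^\sharp F(x)=a(p(x),D/N)F=\int\check a(p(x),z)F(x-z/N)\,dz .$$
The kernel of $a^\sharp$ is bounded by $C\langle p(x)\rangle^C\kappa_N(x-x')$, where $\kappa_N(x)=N^2\langle Nx\rangle^{-5}$. So $a^\sharp$ has norm $\lesssim L^C$ on every $L^r$.

Fix a real radial $\tilde\chi\in C_c^\infty(\mathcal A)$ equal to 1 on $\operatorname{supp}\chi$. Put
$$\Pi=\tilde\chi(D/N),\qquad\iota(\xi)=\chi_0(N\xi/n),\qquad\lambda(p,\xi)=\sqrt{(1+|p|^2)|\xi|^2-(p\cdot\xi)^2}\ \ge|\xi| .$$
For either fluid, let
$$\zeta=\mp J\eta,\qquad f=J\partial_t^\pm\eta,\qquad\psi=\psi_\pm=K(\zeta)f,\qquad\mathbf f=(\nabla\psi,-f).$$
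Lemma 2(a) gives $\|\mathbf f\|_2\lesssim L$.

The next lemma is a quantitative form of the paralinearization in [AMe]. Its proof tests against explicit harmonic functions, in the spirit of [AFM].

**Lemma 5.** Let $\varphi=\chi$ or $\varphi=\iota\chi$. For $N\ge2$,
$$N\varphi(D/N)\psi=\Pi(\varphi/\lambda)^\sharp f+N^{-1}r_N,$$
where, for every real $s\ge0$,
$$[r_N]_{s,4/3}\lesssim L^C\big(Y_0\|\mathbf f\|_{H^s}+Y_s\big).$$

*Proof.* Since $\lambda$ is even in $p$, we may take $p=\nabla P_{\le N}\zeta$.

*Step 1: an exact identity.* Let $\Gamma(X)=1/(4\pi|X|)$ on $\mathbb R^3$. Put $\theta=\partial_y^3\Gamma$ and $\mathcal G=\nabla_{x,y}\theta$. For fixed $x$, the function
$$(x',y')\mapsto\theta\big(N(x-x'),\,1+N(\zeta(x)-y')\big)$$
is harmonic and decaying below the graph of $\zeta$. Lemma 2(b), applied with its Neumann datum as $h$, gives
$$\int\mathcal G\big(z,\,1+N(\zeta(x)-\zeta(x-z/N))\big)\cdot\mathbf f(x-z/N)\,dz=0.\tag{10}$$

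If $A\ge1$ and $|\delta|\le A|z|$, then $|(z,1+\delta)|\gtrsim\langle z\rangle/A$. Also, $\mathcal G$ is homogeneous of degree $-5$. Therefore $\mathbf k(p,z)=\mathcal G(z,1+p\cdot z)$ satisfies
$$|\partial_p^\alpha\mathbf k|\lesssim\langle p\rangle^{C_\alpha}\langle z\rangle^{-5}.$$
Replacing $\zeta$ by $P_{\le N}\zeta$ in the kernel of (10) produces
$$G(x)=\int\mathbf k(\bar p(x,z),z)\cdot\mathbf f(x-z/N)\,dz,\qquad\bar p(x,z)=\int_0^1p(x-\tau z/N)\,d\tau .$$
By (10), the mean value theorem and Hölder's inequality,
$$\|G\|_{4/3}\lesssim L^CN\|\zeta-P_{\le N}\zeta\|_4.\tag{11}$$

*Step 2: the frozen symbol.* For constant $p$, put $\mu=(\lambda-ip\cdot\xi)/(1+|p|^2)$. In the variables $(z,r)$ with $r=y-p\cdot z$, the Laplacian is $(\nabla-p\partial_r)^2+\partial_r^2$. Solving the resulting ODE in $r$ shows that the Fourier transform in $z$ of $\Gamma(z,r+p\cdot z)$ is $e^{-\mu r}/(2\lambda)$ for $r>0$. Hence
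$$\hat{\mathbf k}(p,\xi)=-\frac{\mu^3e^{-\mu}}{2\lambda}\,(i\xi+\mu p,\,-\mu).$$
We have $|\mu|=|\xi|/\langle p\rangle$ and $(i\xi+\mu p)\cdot i\xi=-\lambda\mu$. Thus $q=2\varphi e^\mu\mu^{-4}$ is a symbol, and
$$(q\hat{\mathbf k})^\sharp\mathbf f=N\varphi(D/N)\psi-(\varphi/\lambda)^\sharp f .\tag{12}$$

*Step 3: the freezing error.* We have
$$q^\sharp G-(q\hat{\mathbf k})^\sharp\mathbf f=\iint\gamma_{z,z'}(x)\cdot\mathbf f\big(x-(z+z')/N\big)\,dz\,dz',$$
where
$$\gamma_{z,z'}(x)=\check q(p(x),z')\big[\mathbf k(\bar p(x-z'/N,z),z)-\mathbf k(p(x),z)\big].$$
The difference $\bar p(x-z'/N,z)-p(x)$ is an integral of translates of $\nabla p$, of total weight at most $(|z|+|z'|)/N$. So each term of $\nabla^l\gamma_{z,z'}$ contains a product of translates of derivatives $\nabla^{l_i}p$, with $l_i\ge1$ and $\sum l_i=l+1$. Hölder's inequality and Gagliardo–Nirenberg interpolation between $\|p\|_\infty$ and $\|\nabla^{l+1}p\|_4$ give
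$$\|\nabla^l\gamma_{z,z'}\|_4\lesssim L^CN^{-1}\langle z\rangle^{-4}\langle z'\rangle^{-4}\|\nabla^{l+1}p\|_4\qquad(l\ge0).$$
Splitting $\gamma$ at frequency $N/16$ gives
$$\|\Pi(\gamma F)\|_{4/3}\lesssim\|\gamma\|_4\sum_{M\sim N}\|P_MF\|_2+N^{-l}\|\nabla^l\gamma\|_4\|F\|_2 .$$
By (12), $r_N=N\Pi(q\hat{\mathbf k})^\sharp\mathbf f$. Combining the last two bounds with (11),
$$\|r_N\|_{4/3}\lesssim L^C\Big(Y_0\sum_{M\sim N}\|\mathbf f_M\|_2+\sum_M\min\big\{(N/M)^2,(M/N)^l\big\}M^2\|\eta_M\|_4\Big).$$
Take $l>s$ and apply Young's inequality for sequences. ∎

**Lemma 6.** For integers $s\ge0$,
$$\|\mathbf f\|_{H^s}\lesssim L^CX_s,\qquad\|\mathbf f\|_4\lesssim L^CY_0,\qquad\|\mathcal N_\zeta(f)\|_{W^{s,4/3}}\lesssim L^CY_0^2X_s .$$

*Proof.* Use Lemma 5 with $\varphi=\chi$, together with the Bernstein bounds $\|r_N\|_4\lesssim N\|r_N\|_{4/3}$ and $\|r_N\|_2\lesssim N^{1/2}\|r_N\|_{4/3}$. The first gives the $L^4$ estimate. For $s\ge1$, the second gives
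$$\|\mathbf f\|_{H^s}\lesssim L^C\big(X_s+Y_0\|\mathbf f\|_{H^{s-1/2}}\big)\lesssim L^C\big(X_s+Y_0\|\mathbf f\|_{H^s}^{1-1/(2s)}\big).$$
Since $Y_0\lesssim X_{1/2}\lesssim X_s^{1/(2s)}$, Young's inequality proves the $H^s$ estimate.

By (3), $\mathcal N_\zeta(f)=A(\nabla\zeta):\mathbf f\otimes\mathbf f$, where $A$ and its derivatives are bounded. For $s=0$ use Hölder's inequality. For $s\ge1$, the standard product and composition estimates bound its $W^{s,4/3}$ norm by
$$C\|\mathbf f\|_4\|\mathbf f\|_{H^s}+CL^C\|\nabla^{s+1}\zeta\|_4\|\mathbf f\|_4^2\lesssim L^CY_0^2X_s.\qquad∎$$

## 5. Reduction to a Schrödinger equation

Call a sequence $(F_N)_{N\ge2}$ an *error* if $F_N$ has spectrum in $N\mathcal A$ and, for every integer $s\ge0$,
$$\Big(\sum_NN^{2s}\|F_N\|_{L^2+L^{4/3}}^2\Big)^{1/2}\lesssim L^C(Y_0^2X_s+Y_s).\tag{13}$$
Write $\equiv$ for equality modulo errors.

Let $a$ be a real symbol and $m\in C_c^\infty$. The operators
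$$N[m(D/N),a^\sharp],\qquad N\big((a^\sharp)^*-a^\sharp\big),\qquad N^{-1}\partial_t(a^\sharp)\tag{14}$$
map $L^2$ to $L^{4/3}$ with norm $\lesssim L^CY_0$. This follows from the kernel formula, Hölder's inequality and the bounds
$$\|p(\cdot-z/N)-p\|_4\lesssim|z|N^{-1}Y_0,\qquad\|p_t\|_4\lesssim NY_0 .$$

Define
$$w=v+\sum_\pm\rho_\pm J\psi_\pm,\qquad b=\rho\,\iota^2\tilde\chi/\lambda,\qquad\mathsf B=\Pi b^\sharp\Pi,\qquad\mathsf C=1-\frac{\mathsf B}{2N}.$$
Equation (7) and Lemma 6 give $\partial_tw_N\equiv-\Delta^2\eta_N$. Lemmas 5 and 6 give
$$w_N=v_N+N^{-1}\mathsf Bv_N+N^{-2}R_N,\qquad R_N\equiv0 .$$
Here the terms $c_\pm\cdot\nabla\eta_N$ are included in $R_N$; they contribute $O(L^CN^2\|\eta_N\|_2)$ in $L^2$. Substituting this relation into itself,
$$v_N=(1-N^{-1}\mathsf B)w_N+N^{-2}\big(\mathsf B^2v_N+N^{-1}\mathsf BR_N-R_N\big).$$
By (14), therefore, $\Delta v_N\equiv\Delta(1-N^{-1}\mathsf B)w_N\equiv\mathsf C\Delta\mathsf Cw_N$.

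Now set
$$Z_N=\Delta\eta_N+i\mathsf Cw_N .$$
Since $b$ is real and even in $\xi$, we have $\operatorname{Re}Z_N=\Delta\eta_N$. The preceding relations and (14) give $\partial_tZ_N\equiv-i\mathsf C\Delta Z_N$. Symmetrizing by (14),
$$i\partial_tZ_N\equiv\Delta Z_N+N\mathsf AZ_N,\qquad\mathsf A=\tfrac12\Pi\big(a^\sharp+(a^\sharp)^*\big)\Pi,\qquad a=\tfrac12|\xi|^2b.\tag{15}$$
The operator $\mathsf A$ is self-adjoint, and $a$ is even in $p$.

For any fixed $N_0\ge2$, with sums over $N\ge N_0$, we claim that
$$X_s\approx1+[Z_N]_{s,2},\qquad Y_s\lesssim[Z_N]_{s,4}+L^CX_s.\tag{16}$$
Frequencies below $N_0$ are controlled by (8). Lemma 6 gives
$$[Z_N-\Delta\eta_N-iv_N]_{s+1,2}\lesssim L^CX_s .$$
With Bernstein's inequality, this proves the second claim.

For $s\ge1$, the same bound shows that the discrepancy in the first claim is at most $CL^CX_{s-1}\lesssim(\log(1+X_s))^CX_s^{1-1/s}$, which can be absorbed.

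For $s=0$, Lemma 2(a) bounds $\nabla\psi=V_f+B_f\nabla\zeta$ in $L^2+L^{4/3}$ in terms of $E$ alone. Hence $\|w_N-v_N\|_2\lesssim N^{-1/2}$. Also $\|\mathsf C\|_{L^2\to L^2}\lesssim1$ by (9). This proves (16).

## 6. Dispersive estimates without loss

Let $I=[t_0,t_0+T]\subset[0,T_*]$ with $T\le1$. Following [KPV, IK], use the lateral norms
$$\|F\|_{q,r;j}=\|F\|_{L^q_{x_j}L^r_{x_{3-j},\,t\in I}},\qquad\mathfrak m=\max_{j=1,2}\sup_MM^{1/4}\|\nabla\eta_M\|_{2,\infty;j}.$$
Below, $C(\mathfrak m)\ge1$ denotes an increasing function of $\mathfrak m$.

Fix a small absolute constant $\epsilon$. Take a finite smooth partition of unity $(\pi_\nu)$ on $\mathcal A$, with $\pi_\nu$ supported within distance $\epsilon$ of a point $\xi^\nu\in\mathcal A$. Choose $j(\nu)$ with $|\xi^\nu_{j(\nu)}|\ge1/8$. By (14) and (15), $Z_N^\nu=\pi_\nu(D/N)Z_N$ satisfies
$$i\partial_tZ_N^\nu=(\Delta+N\mathsf A)Z_N^\nu+F_N^\nu,\qquad F_N^\nu\equiv0 .$$
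Put
$$d_N=\|Z_N(t_0)\|_2+\sum_\nu\|F_N^\nu\|_{L^{4/3}(I;L^2+L^{4/3})}.$$

**Lemma 7.** There is $N_0$, depending only on $E$ and the parameters, such that for $N\ge N_0$,
$$\|Z_N\|_{L^\infty(I;L^2)}+\|Z_N\|_{L^4(I\times\mathbb R^2)}\le C(\mathfrak m)d_N.\tag{17}$$
Moreover, for every set $\mathcal I\subset I$ of at most $2N^4$ points and for $j=1,2$,
$$\Big\|\sup_{t\in\mathcal I,\ x_{3-j}}|Z_N|\Big\|_{L^2_{x_j}}\le C(\mathfrak m)N^{1/2}(\log N)^{3/2}d_N.\tag{18}$$

*Proof.* It suffices to treat each $Z=Z_N^\nu$. Write $F=F_N^\nu$, and let $S$ be the left side of (17) for $Z$. The norms of $Z$ used below are finite because $Z$ is band-limited.

*Step 1: local smoothing.* Let $j=j(\nu)$, $\ell=\|Z\|_{\infty,2;j}$ and $H=\mathbf 1_{\{x_j>r\}}$. Since $\mathsf A$ is self-adjoint,
$$\sup_I\|Z\|_2^2\lesssim d_N^2+d_NS,$$
and
$$\frac12\frac d{dt}\|HZ\|_2^2=-\operatorname{Im}\int_{x_j=r}\bar Z\,\partial_jZ+N\operatorname{Im}\langle\mathsf A(1-H)Z,HZ\rangle+\operatorname{Im}\langle F,HZ\rangle .$$
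Integrate this identity over $I$. The frequency localization gives
$$\|(\partial_j-iN\xi_j^\nu)Z\|_{\infty,2;j}\le C\epsilon N\ell,$$
with $C$ absolute.

By (9), the kernel of $\mathsf A$ is bounded by $C(\log N)^C\kappa_N(x-x')$, uniformly in time. For fixed $z=x-x'$, the condition $x_j>r\ge x_j'$ confines $x_j$ to an interval of length at most $|z|$. The term containing $\mathsf A$ therefore contributes at most
$$CN(\log N)^C\ell^2\int|z|\kappa_N(z)\,dz\lesssim(\log N)^C\ell^2 .$$
Taking the supremum over $r$ gives
$$\tfrac18N\ell^2\le C\epsilon N\ell^2+C(\log N)^C\ell^2+C(d_N^2+d_NS).$$
For $\epsilon$ small and $N_0$ large, we conclude that
$$N\ell^2\lesssim d_N^2+d_NS.\tag{19}$$

*Step 2: the flat flow.* Let $\mathsf A_0$ be $\mathsf A$ with $p=0$. Set
$$e(t)=e^{-it(\Delta+N\mathsf A_0)}=e^{itN^2\omega(D/N)},\qquad\omega(\xi)=|\xi|^2-N^{-1}\tilde\chi(\xi)^2a(0,\xi).$$
For $N_0$ large, $\omega$ is uniformly convex with uniformly controlled derivatives, and $|\partial_{j(\nu)}\omega|\gtrsim1$ near $\operatorname{supp}\pi_\nu$. For $h$ with spectrum in $N\mathcal A$, and for all $\nu$ and $j$,
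$$\begin{aligned}
\|e(t)h\|_{L^4_{t,x}}&\lesssim\|h\|_2,\\
\|\pi_\nu(D/N)e(t)h\|_{\infty,2;j(\nu)}&\lesssim N^{-1/2}\|h\|_2,\\
\|e(t)h\|_{2,\infty;j}&\lesssim(N\log N)^{1/2}\|h\|_2 .
\end{aligned}\tag{20}$$

Indeed, stationary phase bounds the frequency-localized kernel by $CN^2(1+N^2|t|)^{-1}$. The first estimate follows by $TT^*$. The second is Plancherel's theorem after changing variables from $\xi_{j(\nu)}$ to $\omega$.

For the third, integration by parts bounds the kernel by $CN^2\langle Nx\rangle^{-2}$ when $|x|\ge CN|t|$. Its supremum over $|t|\le1$ and $x_{3-j}$ is thus at most
$$CN^2\langle Nx_j\rangle^{-1}\mathbf 1_{\{|x_j|\le CN\}}+CN^2\langle Nx_j\rangle^{-2}.$$
This has $L^1$ norm $O(N\log N)$, and $TT^*$ applies again.

*Step 3: the first-order perturbation.* Since $a$ is even in $p$, the difference $a(p,\xi)-a(0,\xi)$ vanishes to second order at $p=0$. With $\varpi=|p|\langle p\rangle^C$, we obtain
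$$|\langle(\mathsf A-\mathsf A_0)Z,\Phi\rangle|\lesssim\|\varpi\,(\kappa_N*|Z|)\|_2\ \|\varpi\,(\kappa_N*|\Phi|)\|_2 .$$
Interpolating with $\|\nabla\eta_M\|_\infty\lesssim1$ gives, for $2\le q<\infty$,
$$\|p\|_{q,\infty;j}\lesssim\sum_M(\mathfrak mM^{-1/4})^{2/q}.$$
Hence $\|\varpi\|_{2,\infty;j}\le C(\mathfrak m)$, and so
$$\|\varpi\,(\kappa_N*|\Phi|)\|_{L^2(I\times\mathbb R^2)}\le C(\mathfrak m)\|\Phi\|_{\infty,2;j}\qquad(j=1,2).\tag{21}$$

Let $W(t)=e(-t)Z(t)$. Pair Duhamel's formula with a unit vector $h$ as in (20), decompose $h$ with the partition $(\pi_\nu)$, and use (20) and (21). For $t<t'$ in $I$,
$$\|W(t')-W(t)\|_2\le C(\mathfrak m)N^{1/2}\|\varpi\,(\kappa_N*|Z|)\|_{L^2([t,t']\times\mathbb R^2)}+C\|F\|_{L^{4/3}([t,t'];L^2+L^{4/3})}.$$
The square of the last norm is at most $d_N^{2/3}\int_t^{t'}\|F\|_{L^2+L^{4/3}}^{4/3}$. By (19) and (21), there is therefore a continuous nondecreasing $\beta:I\to[0,R^2]$ with
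$$\|W(t')-W(t)\|_2^2\le\beta(t')-\beta(t),\qquad R^2=C(\mathfrak m)(d_N^2+d_NS).$$

*Step 4: decomposition into free waves.* We use the step-function argument from the theory of $U^p$ and $V^p$ spaces [HHK]. Choose nested partitions of $I$ into $2^k$ intervals, on each of which $\beta$ increases by at most $2^{-k}R^2$. Let $W^k$ be $W$ frozen at the left endpoints.

Then $W^0=W(t_0)$ and $W^k\to W$ uniformly in $L^2$. The function $W^k-W^{k-1}$ has at most $2^k$ steps, each of norm at most $2^{(1-k)/2}R$. Applying (20) to each step gives
$$S\lesssim d_N+R\sum_k2^{k/4}2^{-k/2}\lesssim d_N+R .$$
By the definition of $R$, this implies $S+R\le C(\mathfrak m)d_N$, which proves (17).

At level $k$, at most $\min(2^k,2N^4)$ steps meet $\mathcal I$. The third estimate in (20) therefore bounds the norm in (18), for $Z$, by
$$C(N\log N)^{1/2}\Big(d_N+R\sum_k2^{-k/2}\min(2^k,2N^4)^{1/2}\Big).$$
The sum is $O(\log N)$, which proves (18). ∎

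## 7. Proof of Proposition 4

Let $\mathcal S_s=\|X_s\|_{L^\infty(I)}+\|Y_s\|_{L^4(I)}$. By (9), every fixed power of $L$ is $\lesssim Y_0^{1/2}$. The right side of (13) is therefore $\lesssim Y_0^{5/2}X_s+Y_0^{3/2}Y_s$. Minkowski's inequality, Hölder's inequality in time and (16) give
$$\Big(\sum_{N\ge N_0}N^{2s}d_N^2\Big)^{1/2}\lesssim X_s(t_0)+T^{1/8}\mathcal S_0^{5/2}\mathcal S_s.\tag{22}$$
Also $\|L^CX_s\|_{L^4(I)}\lesssim T^{1/8}\mathcal S_0^{1/2}\mathcal S_s$. Thus (16), (17) and Minkowski's inequality yield
$$\mathcal S_s\le C_s(\mathfrak m)\big(X_s(t_0)+T^{1/8}\mathcal S_0^{5/2}\mathcal S_s\big).\tag{23}$$

It remains to bound $\mathfrak m$. Assume $T\le N_0^{-4}$. Given $M$, divide $I$ into as few intervals of length at most $M^{-4}$ as possible, and let $\mathcal I$ be the set of their left endpoints $t_i$. On each interval,
$$|\nabla\eta_M(t)-\nabla\eta_M(t_i)|\le M^{-2}\|\nabla v_M\|_{L^2_t(I)} .$$
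By Bernstein's inequality in one variable and (8), the right side is $O(M^{-1/2})$ in $L^2_{x_j}L^\infty_{x_{3-j}}$.

If $TM^4\le1$, then $\mathcal I=\{t_0\}$, and $\nabla\eta_M(t_0)$ is also $O(M^{-1/2})$ in that norm.

Otherwise $M>T^{-1/4}\ge N_0$, and we apply (18) to $\nabla\eta_M=\nabla\Delta^{-1}\operatorname{Re}Z_M$. In this range, $M^{-1/4}(\log M)^{3/2}\lesssim T^{1/32}$. Together with (22), the two cases give
$$\mathfrak m\le A_1+C(\mathfrak m)\,T^{1/32}\mathcal S_0^{7/2},\tag{24}$$
where $A_1$ depends only on $E$.

Put $A_2=E\,C_0(A_1+2)$, with $C_0(\cdot)$ from (23). Suppose that $\mathfrak m\le A_1+2$ and $\mathcal S_0\le A_2+2$. If $T$ is below a threshold depending only on $E$ and the parameters, then (23) and (24) improve these bounds to $\mathfrak m\le A_1+1$ and $\mathcal S_0\le A_2+1$.

Both quantities are continuous in $T$, since only finitely many dyadic frequencies occur. Both satisfy the improved bounds at $T=0$. Hence the bounds hold up to the threshold.

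Finally, decrease $T$, depending also on $s$, and absorb the last term of (23). ∎

## 8. Proof of Theorem 1

Iterating Proposition 4 gives
$$\sup_{[0,T_*]}X_s\le CX_s(0),\tag{25}$$
uniformly in large $n$, with the dependence of $C$ stated in the theorem.

**Stability and uniqueness.** Let $(\eta,v)$ and $(\tilde\eta,\tilde v)$ be bounded in $H^6\times H^4$ on $[0,T_*]$, with $v=\eta_t$ and $\tilde v=\tilde\eta_t$ in $C^1([0,T_*];\mathcal V)$. Suppose that each pair satisfies
$$\|(1+\mathbf K(\eta))v_t+\mathcal L\eta+\mathcal Q(\eta,v)\|_2\le\delta,\qquad0<\delta\le1.\tag{26}$$
Since $\mathbf K\ge0$, both $v_t$ and $\tilde v_t$ are bounded in $L^2$. For $h=\eta-\tilde\eta$, estimate (6) and Lemma 2(c) give
$$\|(1+\mathbf K(\eta))h_{tt}+\Delta^2h\|_2\le C\big(\delta+\|h\|_{H^2}+\|h_t\|_2+\|\nabla h\|_\infty\big).$$
Define
$$\mathcal D^2=\langle(1+\mathbf K(\eta))h_t,h_t\rangle+\|\Delta h\|_2^2+\|h\|_2^2+\delta^2 .$$
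Since $h$ is bounded in $H^3$, we have $\|\nabla h\|_\infty\le C\mathcal D\log(2+1/\mathcal D)$. By Lemma 2(c), $\partial_t\mathbf K(\eta)$ is bounded on $L^2$. Hence
$$\mathcal D'\le C\mathcal D\log(2+1/\mathcal D).$$
By Osgood's lemma, $\sup_{[0,T_*]}\mathcal D\to0$ as $\mathcal D(0)\to0$. Applying this to two exact solutions and letting $\delta\to0$ proves uniqueness.

**Existence.** For a solution of (7), the expression inside the norm in (26) equals
$$\big(\mathbf K(\eta)-J\mathbf K(J\eta)J\big)v_t+\mathcal Q(\eta,v)-J\mathcal Q(J\eta,Jv).$$
By (25) and the positivity of $J\mathbf KJ$, the acceleration $v_t$ is bounded in $L^2$. Since $\nabla\mathbf K$ is bounded on $L^2$, the operator $(1-J)\mathbf K$ and its adjoint have norm $O(1/n)$. Together with Lemma 2(c), (6) and the $H^2$ bound for $\mathcal Q$, this gives (26) with $\delta=O(1/n)$.

The solutions of (7) are therefore Cauchy in $C([0,T_*];H^2\times\mathcal V)$. By interpolation with (25), they converge in $C([0,T_*];H^5\times H^3)$. By (26) and coercivity, $v_t$ converges in $C([0,T_*];\mathcal V)$. The limit solves (5), hence (1), and satisfies (25). Since $T_*$ is arbitrary, the solution is global.

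**Smoothness.** For $H^\infty$ data, (25) holds for every $s$, so $(\eta,v)$ is continuous in time with values in every Sobolev space. We have
$$v_t=-(1+\mathbf K)^{-1}(\mathcal L\eta+\mathcal Q),\qquad\nabla v_t=-\nabla(\mathcal L\eta+\mathcal Q)-\nabla\mathbf Kv_t .$$
By induction on $k$, these identities show that $(\eta,v)\mapsto v_t$ is smooth from $H^{k+5}\times H^{k+2}$ to $H^k$ for every $k\ge0$. Repeated differentiation in time gives $\eta\in C^\infty([0,\infty);H^\infty)$. ∎
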